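# Self-avoiding walk in four dimensions: logarithmic corrections and the Brownian scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study strictly self-avoiding walk on $\mathbb Z^4$ with steps of sufficiently large fixed range. We prove that the number of $n$-step walks is asymptotic to $A\mu_c^n(\log n)^{1/4}$, that the mean-square displacement is asymptotic to a multiple of $n(\log n)^{1/4}$, and that the scaling limit is Brownian motion. We also find the asymptotics of the critical two-point function and of the number of polygons. The results on walks also hold for nearest-neighbour weakly self-avoiding walk, in discrete or continuous time. The proof is an induction on the memory of the walk, and uses neither field theory nor the lace expansion.

## 1. Introduction

### 1.1 The result

Let $X$ be one of the following random walks on $\mathbb Z^4$, started at $0$, with law $P$.

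- **(SO)** Discrete time, with steps uniform on $\Omega=\{x:0<\|x\|_\infty\le L\}$, where $L\ge1$.
- **(NN)** Discrete time, with nearest-neighbour steps.
- **(CT)** Continuous time, with nearest-neighbour steps at total rate $8$.

In discrete and continuous time respectively, a path of duration $n$ has weight
$$W=\prod_{0\le s<t\le n}\big(1-\beta 1_{X_s=X_t}\big),\qquad W=\exp\Big(-\beta\iint_{0\le s<t\le n}1_{X_s=X_t}\,ds\,dt\Big),$$
where $0<\beta\le1$. Put $q_n(x)=E[W;X_n=x]$ and $q_n=E[W]$. Let $P_n$ be the law with density $W/q_n$. Let $D_0$ be the variance of one coordinate of $X_1$, and put
$$\lambda_0=\beta/D_0^2 .$$
Model (SO) with $\beta=1$ is the spread-out *strictly* self-avoiding walk. There $|\Omega|^nq_n$ is the number of $n$-step self-avoiding walks, $P_n$ is uniform on them, and $\lambda_0\asymp L^{-4}$. Model (CT) is the model of [2,3], with $\beta=2g$.

**Theorem 1.** *There are absolute constants $\lambda_*,c>0$ such that the following holds. If $\lambda_0\le\lambda_*$, there are $z_c,A,\mathsf D>0$ such that, as $n\to\infty$ or $|x|\to\infty$:*

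1. $q_n=A\,z_c^{-n}(\log n)^{1/4}\big(1+O((\log n)^{-c})\big)$.
2. $E_n|X_n|^2=4\mathsf D\,n(\log n)^{1/4}\big(1+O((\log n)^{-c})\big)$.
3. *Under $P_n$, the process $(\mathsf Dn)^{-1/2}(\log n)^{-1/8}X_{nt}$, $0\le t\le 1$, converges in law on path space to standard Brownian motion in $\mathbb R^4$.*
4. *The critical two-point function $G_c(x)=\sum_nz_c^nq_n(x)$ (an integral in continuous time) satisfies $G_c(x)\sim A/(2\pi^2\mathsf D|x|^2)$.*
5. *In model (SO), let $q_n^\circ=E[\prod_{0\le s<t<n}(1-\beta1_{X_s=X_t});X_n=0]$ be the weight of rooted oriented polygons. Then $q_n^\circ\sim z_c^{-n}(2\pi\mathsf Dn)^{-2}(\log n)^{-1/2}$.*

*Both $A$ and $\mathsf D/D_0$ equal $(\lambda_0/\pi^2)^{1/4}(1+O(\lambda_0^c))$.*

### 1.2 Previous results, and what is new

The logarithmic corrections are long-standing predictions [5,11,20] with strong numerical support [8]. In dimensions $d\ge5$, the lace expansion gives the corresponding results without logarithms. This is due to Brydges and Spencer [7] for weak self-avoidance and to Hara and Slade [14] for strict self-avoidance; see [20] for spread-out walks.

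In dimension four, the best results concern generating functions of (CT) with small $g$.

- Bauerschmidt, Brydges and Slade proved part 4, with an error estimate [2].
- They also proved that the susceptibility at distance $\varepsilon$ from criticality is asymptotic to $A\varepsilon^{-1}(\log\varepsilon^{-1})^{1/4}$, with $A\sim(g/2\pi^2)^{1/4}$ as $g\downarrow0$ [3]. This gives part 1 only after averaging over $n$. Our amplitude agrees with theirs.
- Finite-order correlation lengths were found in [4], and watermelon exponents in [22].

Iagolnitzer and Magnen [16] treated the two-point function of a related continuum model. The end-to-end distance at fixed length was known only on a hierarchical lattice, by Brydges and Imbrie [6]. For strictly self-avoiding walk on $\mathbb Z^4$, the known results are much weaker: stretched-exponential bounds on $z_c^nq_n$ [13,18] and sub-ballisticity [10], recently made quantitative in [1].

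To my knowledge, parts 1–3 were not known for any finite-range self-avoiding walk on $\mathbb Z^4$, weak or strict, and no part of Theorem 1 was known for a strictly self-avoiding one. A small parameter is still needed: the *nearest-neighbour strictly* self-avoiding walk is not covered.

### 1.3 The method

Forbid only loops of length at most $m$. The resulting walk has an amplitude $a_m$, a diffusion constant $D_m$ and an effective repulsion $w_m$, which is $\beta$ times a non-intersection probability. We show inductively that it forgets its past in time $O(m)$ and obeys a local limit theorem (Section 3). With $u_m=w_m/(2\pi D_m)^2$, we then show (Section 5) that
$$\log\frac{a_{2m}}{a_m}\approx\log\frac{D_{2m}}{D_m}\approx u_m\log2,\qquad \log\frac{w_{2m}}{w_m}\approx-2u_m\log2 .$$
Hence $u_m\sim1/(4\log m)$, which gives the exponent $1/4$.

Two facts close the induction. First, $D_m$ increases, so the crude coupling $\lambda_m=\beta/D_m^2$ stays small and tends to zero. It therefore suffices to treat one intersection sharply and to bound any second intersection crudely. Second, cutting a walk into independent pieces costs only a power of $\lambda_m$, and the mixing errors are smaller than every such power.

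Finite-memory walks are classical [18,20], and induction on the memory was used for $d>4$ in [7,12]. The flow is a rigorous form of direct renormalisation [9,11]. We also use first-intersection decompositions as in Lawler [19], Nagaev's spectral method [21], and Hoeffding's treatment of U-statistics [15].

Sections 2–7 treat (SO) and (CT). Section 8 gives the parity adjustment for (NN).

## 2. Walks with finite memory

### 2.1 Definitions

Independently of $X$, *mark* each pair of times $\xi=(s,t)$, $s<t$, with probability $\beta$. In continuous time the marks form a Poisson process of intensity $\beta$. Write
$$I_\xi=(s,t],\qquad|\xi|=t-s,\qquad\Delta_\xi=X_t-X_s ,$$
and call $I_\xi$ the *span* of $\xi$. A *loop* is a marked pair with $\Delta_\xi=0$. Then $W$ is the probability, given $X$, that there is no loop.

Integrals over times mean sums in discrete time. The mean number of marked pairs having a property that does not involve their own mark is $\beta\int P(\text{property})\,d\xi$. The same holds with $\beta^2$ for two distinct pairs. In continuous time this is Mecke's formula.

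A *memory* $m$ is a power of two. A pair is *short* if $|\xi|\le m$, except that no pair is short when $m=1$. Let $q_n^m$ be the probability that there is no short loop in $[0,n]$. Let $P_n^m$ be the law of the path and marks conditioned on this event. The marks on the other pairs remain independent of the path.

A *segment* is a path $\sigma$ on an interval $[0,t]$ with $\sigma_0=0$. Write $\|\sigma\|=\max_s|\sigma_s|$. Pieces of paths are regarded as segments after translation, and $\emptyset$ is the segment of duration zero. Given $z>0$, put
$$\nu_t(d\sigma)=z^tP\big(X|_{[0,t]}\in d\sigma,\text{ no short loop}\big).$$
For segments $\eta,\zeta$, form the concatenation $\eta X\zeta$ with $X$ occupying the times $[0,n]$, and put
$$Z_n(\eta,\zeta;x)=z^nP\big(X_n=x,\text{ no short loop of }\eta X\zeta\text{ has span meeting }(0,n]\big).$$
Let $Z_n^k(\eta,\zeta)=\sum_xe^{ik\cdot x}Z_n(\eta,\zeta;x)$ and $Z_n(\eta,\zeta)=Z_n^0(\eta,\zeta)$. Dropping constraints gives the *cutting* inequalities
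$$\nu_{s+t}\le\nu_s\otimes\nu_t,\qquad Z_n(\eta,\zeta;x)\le\nu_n(\sigma_n=x).$$

### 2.2 The induction hypotheses

The data at memory $m$ are numbers $z,a,D>0$ and functions $h,\tilde h\ge0$ of segments, with $h(\emptyset)=\tilde h(\emptyset)=\sqrt a$. Put
$$\lambda=\beta/D^2,\quad\ell=\log(1/\lambda),\quad\rho=\lceil\ell^{200}\rceil m,\quad\epsilon=e^{-\ell^2},\quad H=h+\epsilon,\quad\tilde H=\tilde h+\epsilon .$$
Let $p_t(x)=(2\pi t)^{-2}e^{-|x|^2/2t}$. Beside a kernel $Z(\eta,\zeta)$, the expression $h\tilde h$ means $h(\eta)\tilde h(\zeta)$, and likewise for $H\tilde H$.

Hypothesis **(H)** consists of the following statements, for all $\eta,\zeta$.

**(H1)** For $n\ge100m$, $\;|Z_n(\eta,\zeta)-h\tilde h|\le e^{-n/m}$.

**(H2)** For $n\ge\rho$, $k\in[-\pi,\pi]^4$ and $x\in\mathbb Z^4$, both
$$\big|Z_n^k(\eta,\zeta)-h\tilde h\,e^{-Dn|k|^2/2}\big|\quad\text{and}\quad(Dn)^2\big|Z_n(\eta,\zeta;x)-h\tilde h\,p_{Dn}(x)\big|$$
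are at most $(m/n)^{1/3}H\tilde H$.

**(H3)** For $t\le m$, $\;\nu_t(e^{\|\sigma\|/\sqrt{Dm}})\le\lambda^{-4}$. For $n\ge\rho$, $\;E_n^me^{2|X_n|/\sqrt{Dn}}\le\ell$.

**(H4)** With $v_n=\frac14E_n^m|X_n|^2$, we have $|v_{2n}-v_n-Dn|\le\epsilon Dm$ for all powers of two $n\ge\rho$.

**(H5)** For $n\le\lambda^{-1/5}m$, $\;P_n^m(\text{there is a loop})\le\lambda^{1/2}$.

We also use the a priori bounds

**(B)** $D\ge1/8$, and $\nu_t(1)\le\lambda^{-1}$ for all $t$.

Letting $n\to\infty$ in (H1) and (H2) shows that the data are unique.

**Conventions.** Until Section 7, $C$ and $c$ are absolute positive constants that may change from line to line, and $\lambda$ is below an absolute threshold. We write $f\lesssim g$ if $f\le C\ell^Cg$. A quantity is *negligible* if it is $O(e^{-c\ell^2})$. A negligible quantity remains negligible when multiplied by $\lambda^{-C}$.

**The free walk.** Memory $1$ satisfies (H) and (B), with $z=a=h=\tilde h=1$ and $D=D_0$. Indeed, uniformly in $L$, the function $\hat P(k)=Ee^{ik\cdot X_1}$ satisfies the standard bounds
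$$\hat P(k)=1-\tfrac12D_0|k|^2+O(D_0^2|k|^4),\qquad|\hat P(k)|\le e^{-c\min(D_0|k|^2,1)},\qquad\int|\hat P|^2\,dk\le CD_0^{-2}$$
on $[-\pi,\pi]^4$. These give (H2) with error $C/n$. The mean number of loops is at most $C\lambda_0n$, which gives (H5). The other statements are immediate.

### 2.3 First consequences

**Lemma 2.** *Assume (H) and (B).*

*(a) We have $1\le a\le\lambda^{-1}$ and $h,\tilde h\le\sqrt a$. The function $h$ depends only on the last $m$ time units of a segment, and $\tilde h$ only on the first $m$. Also $\nu_t(h)=\nu_t(\tilde h)=\sqrt a$. For $t\ge m$, the measures $\mu_t=\tilde hh\,\nu_t$ form a consistent stationary family of probability measures. Under $P_n^m$, a piece of duration $t$ at distance at least $\ell^2m$ from both ends has law $\mu_t$, up to a negligible error in total variation.*

*(b) For integers $j\ge1$ and $t\le jm$, $\;\nu_t(e^{\|\sigma\|/(j\sqrt{Dm})})\le\lambda^{-C}$.*

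*(c) For $n\ge\rho$, $\;Z_n(\eta,\zeta)\le H\tilde H$ and $Z_n(\eta,\zeta;x)\le2(Dn)^{-2}H\tilde H$. If also $n\le m/\lambda$, then*
$$\sum_x\big|Z_n(\eta,\zeta;x)-h\tilde h\,p_{Dn}(x)\big|\lesssim(m/n)^{1/3}H\tilde H.\tag{2.1}$$

*Proof.* (a) By (H1), $a=\lim\nu_n(1)$, and cutting gives $a\le a^2$. The claims about $h$ follow from $h=\lim Z_n(\cdot,\emptyset)/\sqrt a$, and those about $\tilde h$ are similar. A piece at distances $s,s'$ from the ends has law $Z_s(\emptyset,\sigma)Z_{s'}(\sigma,\emptyset)\nu_t(d\sigma)/\nu_n(1)$. Now apply (H1).

(b) Split $\sigma$ into $j$ pieces of duration at most $m$. By convexity it suffices to bound the exponential moment of one piece. Cut on both sides of that piece, and use (H3) and (B).

(c) The first two bounds follow from (H1) and (H2). For (2.1), sum (H2) over $|x|\le\ell^3\sqrt{Dn}$. By (H3), the remaining $x$ contribute at most $\lambda^{-C}e^{-\ell^3}\le\lambda\epsilon^2$. ∎

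Apart from the bound $a\le\lambda^{-1}$, these proofs need only $\nu_t(1)\le C/\lambda$.

### 2.4 Islands and gaps

Split $(0,n]$ into intervals that are alternately *islands*, of length at least $m$, and *gaps*, of length at least $\rho$. Assume there is at least one gap. A short span either lies in one island or meets exactly one gap. So under $P_n^m$, the island segments $\sigma_i$ and the gap displacements $x_J$ have the exact joint law
$$\frac1{\nu_n(1)}\prod_i\nu(d\sigma_i)\prod_JZ_{|J|}(\sigma_J^-,\sigma_J^+;x_J).\tag{2.2}$$
Here $\sigma_J^\pm$ are the islands adjacent to $J$, or $\emptyset$ at an end of the walk.

Let $\bar E$ denote integration against the following product measure on the islands. An inner island has measure $\tilde HH\nu$, an initial island has $H\nu/\sqrt a$, and a final island has $\tilde H\nu/\sqrt a$. Each factor is a probability measure plus a measure of negligible mass. For an inner island the probability measure is $\mu$. By cutting, the marginal of a factor on a sub-piece is at most $\lambda^{-C}\nu$.

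**Lemma 3.** *Assume (H) and (B). Let $\Psi\ge0$ be a function of the islands. Let $\xi,\xi'$ be pairs with no endpoint in the interior of a gap, and let $J\subset I_\xi$ and $J'\subset I_{\xi'}$ be gaps. Then*
$$E_n^m\Psi\le2\bar E\Psi,\qquad E_n^m[\Psi;\Delta_\xi=x]\le C(D|J|)^{-2}\bar E\Psi .$$
*If $J$ or $J'$ lies outside $I_\xi\cap I_{\xi'}$, then*
$$E_n^m[\Psi;\Delta_\xi=x,\Delta_{\xi'}=x']\le C(D|J|)^{-2}(D|J'|)^{-2}\bar E\Psi .$$

*Proof.* Given all other variables in (2.2), one constraint determines $x_J$, and two constraints determine $x_J$ and $x_{J'}$. Use the pointwise bound of Lemma 2(c) for these gaps and the summed bound for the others. ∎

The same proof applies to two independent walks, with $4$ in place of $2$.

Given a bounded number of *special times*, including the ends of the walk, define the *standard decomposition* as follows. Remove the $m$-neighbourhoods of the special times, and let the gaps be the remaining components of length at least $\rho$. The islands then have total length at most $C\rho$. Hence any union of intervals with special endpoints and total length $r\ge\ell\rho$ contains a gap of length at least $cr$.

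## 3. Increasing the memory

**Proposition 4.** *Suppose that memory $b$ satisfies (H) and (B), and write its data without primes. Let $m$ be a memory with $\lambda^{-1/50}\le m/b\le\lambda^{-1/8}$. Then memory $m$ satisfies (H), and its data, written with primes, obey*
$$\frac{a'}a,\ \frac{D'}D=1+O(\lambda^c),\qquad0\le\log\frac{z'}z\le\frac{C\lambda^{1/2}}m,\qquad\sup_t\nu_t'(1)\le\frac C\lambda.\tag{3.1}$$
*For $n\le\lambda^{-1/4}m$ we also have*
$$\nu_n'\le2\nu_n,\qquad P_n^m\le(1+O(\lambda^c))P_n^b.\tag{3.2}$$

We use a standard perturbation fact [17]. Let $\Pi_0$ be a rank-one projection on a Banach space with $\|\Pi_0\|\le2$. If $\|T-\Pi_0\|\le\delta$ and $\delta$ is small, then
$$T=\gamma\Pi+S,\qquad\Pi S=S\Pi=0,\qquad|\gamma-1|+\|\Pi-\Pi_0\|+\|S\|\le C\delta,\tag{3.3}$$
where $\Pi$ is a rank-one projection, and $\gamma,\Pi$ depend analytically on $T$. To see this, integrate the resolvent around the circle with centre $1$ and radius $1/2$.

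*Proof.* Here $\rho=\lceil\ell^{200}\rceil b$, so $m\ge\ell\rho$. Put $R=\sqrt{Dm}$.

**Step 1: transfer operators.** Let $\mathcal B$ be the space of bounded measurable functions of segments that depend only on the last $m$ time units, with norm $\|f\|=\sup|f|/H$. Define
$$T_t^kf(\eta)=z^tE\big[e^{ik\cdot X_t}f(\eta X);\text{ no short loop of }\eta X\text{ ends in }(0,t]\big],$$
with memory $b$. Define $U_t^k$ in the same way, with the same $z$ but with memory $m$. We omit $k$ when it is $0$. Both families are semigroups on $\mathcal B$, and
$$Z_n^k(\cdot,\zeta)=T_{n-t}^kZ_t^k(\cdot,\zeta),\qquad T_{t+m}^kf(\eta)=\int Z_t^k(\eta,\sigma)e^{ik\cdot\sigma_m}f(\sigma)\,\nu_m(d\sigma).\tag{3.4}$$
The same identities hold for memory $m$.

The first identity gives $T_th=h$. Thus $T_{2m}H=h+\epsilon Z_{2m}(\cdot,\emptyset)$, and $\|T_{2m}\|$ exceeds $1$ by at most a negligible amount. Let $\varphi(f)=\nu_m(\tilde hf)$. By the second identity and (H1), $T_{2m}-h\otimes\varphi$ has negligible norm. By (H2),
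$$\|T_{2m}^k\|\le e^{-R^2|k|^2/2}+O(\lambda^c)\qquad(k\in[-\pi,\pi]^4).$$

The operator $T_{2m}-U_{2m}$ is positive, and counts only paths containing a loop. So for real $k$, (3.4) and Lemma 2(c) give
$$\|U_{2m}^k(T_{2m}^k-U_{2m}^k)\|\le\nu_m\big(\tilde H\,(T_{2m}-U_{2m})H\big)\le\mu_{3m}(\text{there is a loop})+\text{negligible}\le2\lambda^{1/2}.$$
The last step uses Lemma 2(a) and (H5) with $n=5m$. The same estimate gives $\varphi(U_{2m}h)=1-O(\lambda^{1/2})$. Writing $U^k_{4m}=U^k_{2m}T^k_{2m}-U^k_{2m}(T^k_{2m}-U^k_{2m})$, we conclude that
$$\Big\|U_{4m}-\frac{U_{2m}h\otimes\varphi}{\varphi(U_{2m}h)}\Big\|\le C\lambda^{1/2},\qquad\|U_{4m}^k\|\le e^{-R^2|k|^2/2}+O(\lambda^c).\tag{3.5}$$

**Step 2: (H1).** By (3.3), $U_{4m}=\gamma\Pi+S$ with $|\gamma-1|+\|S\|\le C\lambda^{1/2}$. The number $\gamma$ is real, since it is the only spectral point near $1$ of a real operator. Put $z'=z\gamma^{-1/(4m)}$ and $T_t'^k=(z'/z)^tU_t^k$.

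The projection $\Pi=\lim_jT'_{4mj}$ is positive and commutes with each $T_t'$. So $T'_t\Pi=\chi(t)\Pi$, where $\chi\ge0$ is multiplicative and locally bounded, and $\chi(4m)=1$. This forces $\chi\equiv1$.

Write $n=4mj+t$ with $m\le t<5m$. Then $Z_t'\le2Z_t\le2H\tilde H$, so (3.4) gives
$$\big|Z_n'(\eta,\zeta)-[\Pi Z_m'(\cdot,\zeta)](\eta)\big|\le C\lambda^{-1}(C\lambda^{1/2})^j\le e^{-n/m}\qquad(n\ge100m).$$
Let $a'$ be the limit for $\eta=\zeta=\emptyset$. Take $n=\lceil\ell^3\rceil m$. By (H5), $q_n^m/q_n^b\ge1-\lambda^{1/2}$, so $a'=a(1+O(\ell^3\lambda^{1/2}))>0$. Since $\Pi$ has rank one, the limit kernel has the form $h'\tilde h'$. This proves (H1) for memory $m$. Since $q_n^m\le q_n^b$, we have $z'\ge z$.

All of (3.1) now follows, except the claim about $D'$. So does (3.2): use (H5) for $n\le\ell^3m$, and (H1) at both memories for larger $n$.

**Step 3: (H5) and short-time tails.** Lemma 3 at memory $b$ gives $P_n^b(\Delta_\xi=0)\le C(Dm)^{-2}$ whenever $|\xi|>m$. By (3.2), for $n\le2\lambda^{-1/5}m$,
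$$P_n^m(\text{there is a loop})\le C\beta n^2(Dm)^{-2}\le C\lambda^{3/5}.\tag{3.6}$$

Next let $t\le m$, and split $\sigma$ into pieces $\sigma^{(j)}$ at the multiples of $\rho$. Then
$$e^{2\|\sigma\|/R}\le\sum_je^{2|\sigma_{j\rho}|/R}\,e^{2\|\sigma^{(j)}\|/R}.$$
There are at most $\lambda^{-1/8}$ terms. In each term, cut $\nu_t$ on both sides of $\sigma^{(j)}$. The first piece contributes at most $\ell/\lambda$, by (H3). The second contributes at most $2/\lambda$, by Lemma 2(b) and Hölder's inequality, because $(\rho/b)\sqrt{Db}/R\lesssim\lambda^{1/100}$. The third contributes at most $1/\lambda$. With (3.2),
$$\nu_t'(e^{2\|\sigma\|/R})\le\lambda^{-7/2}\qquad(t\le m).\tag{3.7}$$

Once we know that $D'/D=1+O(\lambda^c)$, the bounds (3.6) and (3.7) give (H5) and the first half of (H3). The proofs of Lemma 2(a,b) already apply to the primed objects, with $R$ as the length scale.

**Step 4: small frequencies.** Give $\mathcal B$ the new norm $\|f\|_*=\sup|f|/H_*$, where $H_*=h'+\epsilon^2$. Put $\tilde H_*=\tilde h'+\epsilon^2$. Let $\tau$ be the power of two in $[\ell^3m,2\ell^3m)$. By (3.4) and Step 2, $T_\tau'$ differs negligibly in this norm from the rank-one projection $\Pi_0f=h'\,\nu_m'(\tilde h'f)$, and $\|\Pi_0\|_*\le2$.

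For $k\in\mathbb C^4$ put $\kappa=\ell^7R|k|$. Suppose $\kappa\le1$ and $\tau\le t\le2\tau$. If $|X_t|\le\ell^6R$, then $|e^{ik\cdot X_t}-1|\le2/\ell$. By Lemma 2(b), the $\nu'_t$-integral of $1+|e^{ik\cdot X_t}|$ over the remaining paths is at most $\lambda^{-C}e^{-\ell^3/6}\le\epsilon^5$. Therefore
$$\|T_\tau'^k-\Pi_0\|_*\le C/\ell,\qquad|Z_t'^k|\le2H_*\tilde H_* .$$
Apply (3.3) to $T_\tau'^k$, and write the eigenvalue as $e^{-\psi(k)}$, with $\psi$ analytic and $|\psi|\le1$. For $n=j\tau+t$ with $\tau\le t<2\tau$, (3.4) gives
$$Z_n'^k(\eta,\zeta)=e^{-j\psi(k)}\alpha_t^k(\eta,\zeta)+O(e^{-j})H_*\tilde H_*,\tag{3.8}$$
where $\alpha_t^k$ is analytic in $k$ and bounded by $CH_*\tilde H_*$.

Letting $j\to\infty$ at $k=0$ shows that $\psi(0)=0$ and $\alpha_t^0=h'\tilde h'$. Lattice symmetries conjugate the operators $T_\tau'^k$ into one another, so $\psi$ is invariant under them. Also $\overline{\psi(k)}=\psi(-k)$ for real $k$. By Cauchy's estimates there is a real number $D'$, with $|\tau D'|\le C\ell^{14}R^2$, such that for $\kappa\le1/2$,
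$$\psi(k)=\tfrac12\tau D'\,k\cdot k+O(\kappa^4),\qquad\alpha_t^k=h'\tilde h'+O(\kappa)H_*\tilde H_*.\tag{3.9}$$
In particular, $j\psi(k)=\frac12nD'\,k\cdot k+O(\kappa^2+j\kappa^4)$.

Take $n\asymp\lambda^{-1/20}m$ and a real $k$ with $Dn|k|^2=1$. Then (3.8) gives
$$E_n^me^{ik\cdot X_n}=e^{-D'/2D}(1+O(\lambda^c))+O(\lambda^c).$$
By (3.2), and (H2) at memory $b$, the left side is $e^{-1/2}+O(\lambda^c)$. Hence $D'=D(1+O(\lambda^c))$. It follows that $H_*\le H'$ and $\tilde H_*\le\tilde H'$.

From now on let $n\ge\rho'$ and $N=n/m$, so $N\ge\ell^{200}/2$ and $j\ge\sqrt N$.

Apply (3.8) with $\eta=\zeta=\emptyset$ and with $k$ equal to $\pm4i/\sqrt{D'n}$ times a coordinate vector. This gives $E_n^me^{2|X_n|/\sqrt{D'n}}\le C$, the second half of (H3).

If $n$ is a power of two, then $t=\tau$. Differentiating (3.8) twice at $k=0$, with Cauchy's estimate for the remainder, gives
$$v_n'=D'n+\text{const}+O\big(\ell^{14}R^2Ne^{-\sqrt N}\big),$$
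with a constant independent of $n$. This proves (H4).

**Step 5: (H2).** Let $k\in[-\pi,\pi]^4$ and $y=|k|\sqrt{D'n}$.

If $R|k|\le\ell^{-14}$, then $\kappa^4\le R^2|k|^2$, so (3.9) gives $\operatorname{Re}j\psi(k)\ge y^2/4$. Since $\kappa\le2\ell^7y/\sqrt N$, (3.8) yields
$$\big|Z_n'^k-h'\tilde h'e^{-y^2/2}\big|\le C\Big(\ell^{28}N^{-1/2}(1+y)^4e^{-y^2/4}+e^{-\sqrt N}\Big)H_*\tilde H_*.\tag{3.10}$$

If $R|k|\ge\ell^{-14}$, then (3.5) gives $\|T_{4m}'^k\|\le\exp(-\ell^{-28}/3)$ in the original norm. So $|Z_n'^k|$ and $|Z_{n-4m}'^k|$ are at most $\lambda^{-C}e^{-\sqrt N}$.

To integrate over these $k$, split $n$ into lengths $m,m,n-4m,m,m$. As in (2.2),
$$|Z_n'^k(\eta,\zeta)|\le\lambda^{-C}e^{-\sqrt N}\iint|Z_m'^k(\eta,\sigma)|\,|Z_m'^k(\sigma',\zeta)|\,\nu_m'(d\sigma)\nu_m'(d\sigma').$$
By Lemma 2(c) at memory $b$, $\sum_xZ_m'(\cdot,\cdot\,;x)^2\le\lambda^{-C}R^{-4}$. By Cauchy–Schwarz and Parseval, the integral of $|Z_n'^k|$ over these $k$ is at most $\lambda^{-C}R^{-4}e^{-\sqrt N}$. The Gaussian term obeys the same pointwise and integral bounds on $\{k\in\mathbb R^4:R|k|\ge\ell^{-14}\}$.

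Finally, $\lambda^{-C}e^{-\sqrt N}\le N^{-3}\epsilon^4$ and $C\ell^{28}N^{-1/2}\le\frac12N^{-1/3}$. So these bounds and (3.10) give the first half of (H2). Fourier inversion gives the second half. ∎

## 4. The effective repulsion

For two paths $X,X'$, mark the *mutual* pairs $\xi=(s,t)$ in the same way as before, where $s$ is a time of $X$ and $t$ is a time of $X'$. Put $\Delta_\xi=X'_t-X_s$. A *hit* is a marked pair, mutual or not, with $\Delta_\xi=0$.

Let $Q_m$ be the set of points of $[-m,m]^2$ that precede $(0,0)$ lexicographically. For two-sided paths with $X_0=X_0'=0$, let $F_m$ be the event that there is no mutual hit in $Q_m$. At memory $m$, define
$$w=\beta\,(\mu_{2m}\otimes\mu_{2m})(F_m),\qquad u=\frac w{(2\pi D)^2}\le\frac\lambda{4\pi^2},$$
where both segments are recentred at their midpoints.

For two segments, let $\operatorname{vol}(\sigma,\sigma')$ be the mean, over the marks, of the number of distinct values of $\Delta_\xi$ at marked mutual pairs. This is the mean number of relative translations that produce a hit. Our last hypothesis is

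**(V)** $\;w\ge\lambda^2\beta$, and $(\nu_m\otimes\nu_m)\big(e^{\operatorname{vol}/(wm^2)}\big)\le\lambda^{-3}$.

**Lemma 5.** *In Proposition 4, suppose also that $b$ satisfies (V) and that $w'\ge w/2$. Then $m$ satisfies the second inequality of (V).*

*Proof.* Let $X,X'$ be independent with law $P_m^b$, and let $M=m/b$. Divide $(0,m]^2$ into $M^2$ half-open squares $\Gamma$ of side $b$. Let $\operatorname{vol}_\Gamma$ be the volume of the two corresponding segments. Call $\Gamma$ *inner* if it is at distance at least $2\rho$ from the boundary.

Call a marked pair $\xi$ in an inner square *leading* if no marked pair in $\xi+Q_b$ has the same value of $\Delta$. Let $wb^2Y_\Gamma$ be the mean number of leading pairs in $\Gamma$, given the paths.

Leading pairs in one square have distinct values, so $wb^2Y_\Gamma\le\operatorname{vol}_\Gamma$. The variable $Y_\Gamma$ depends on one window of duration $3b$ in each walk. By the definition of $w$, it has mean $1$ under $\mu\otimes\mu$. Considering the lexicographically first marked pair with each value, we get
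$$\frac{\operatorname{vol}(X,X')}{wm^2}\le\frac1{M^2}\sum_{\Gamma\text{ inner}}Y_\Gamma+\frac1{M^2}\sum_{\Gamma\text{ not inner}}\frac{\operatorname{vol}_\Gamma}{wb^2}=:S_1+S_2 .$$
By cutting and (V), $Ee^{\operatorname{vol}_\Gamma/(wb^2)}\le\lambda^{-C}$. The proportion of squares that are not inner is $\lesssim1/M$. So Jensen's inequality gives $Ee^{4S_2}\le2$.

Put $d=2\rho/b$. Group the inner squares, indexed by $(i,j)$, according to $j-i$ and $i\bmod d$. There are at most $2Md$ groups, each with at most $2M/d$ squares. Within a group, the windows are separated by at least $\rho$ in both walks, so they can be taken as islands. With $\theta=8d/M$, convexity and Lemma 3 give
$$Ee^{4S_1}\le4\max_{\text{groups}}\prod_\Gamma(\tilde HH\nu_{3b})^{\otimes2}\big(e^{\theta Y_\Gamma}\big).$$
In each factor, the set $\{Y_\Gamma>\ell^2\}$ contributes negligibly, by (V). Off this set, $e^{\theta Y_\Gamma}\le1+\frac32\theta Y_\Gamma$. So each factor is at most $1+2\theta$, and $Ee^{4S_1}\le4e^{32}$.

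By Cauchy–Schwarz, $Ee^{2\operatorname{vol}/(wm^2)}\le C$. Since $\nu'_m\le2\nu_m$ and $w'\ge w/2$, the required integral is at most $C\lambda^{-2}\le\lambda'^{-3}$. ∎

## 5. Doubling the memory

We now label the data by their memory.

**Proposition 6.** *Let $\lambda=\lambda_m$, and let $K$ be the least power of two with $K\ge\lambda^{-1/40}$. Put $b=m/K$ and $b_-=m/K^2$. Suppose that the memories $b_-,b,m$ satisfy (H), (B) and (V), and that their values of $D$, and of $w$, agree within a factor $2$. Then $2m$ satisfies (H), and each of*
$$\log\frac{a_{2m}}{a_m},\qquad\log\frac{D_{2m}}{D_m},\qquad-\frac12\log\frac{w_{2m}}{w_m}$$
*equals $u_b\,(\log2+O(\lambda^c))$.*

Proposition 4 with base $b$ applies to both $m$ and $2m$. In particular it gives (H) for $2m$.

In this section $D,w,u$ refer to memory $b$. By (V), $u\ge c\lambda^3$, so negligible errors are $O(u\lambda^c)$. Let $n_0$ be the power of two in $[\ell^{201}m,2\ell^{201}m)$. We work in two settings, writing $\mathbb P$ for the law in each.

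**Setting I.** There is one walk, with law $P_n^b$, where $n\in\{n_0,2n_0\}$. The event $F$ is the whole space.

**Setting II.** There are two independent walks with law $P_{2n_0}^b$, indexed by $[-n_0,n_0]$, with $X_0=X_0'=0$. Here $F=F_b$, so $\mathbb P(F)=w/\beta$ up to a negligible error. The span $I_\xi$ of a mutual pair $(s,t)$ consists of the times of $X$ between $0$ and $s$ and the times of $X'$ between $0$ and $t$. Its length is $|\xi|=|s|+|t|$.

A pair within one walk is *old* if $b<|\xi|\le m$, and *new* if $m<|\xi|\le2m$. A mutual pair is old if it lies in $Q_m\setminus Q_b$, and new if it lies in $Q_{2m}\setminus Q_m$. Let $\mathcal N$ be the set of new pairs. Let $\mathcal O$ be the event that there is no old hit. Let $\mathcal E\subset\mathcal O$ be the event that, in addition, there is a new hit.

**Lemma 7.** *We have $\mathbb P(\mathcal O\mid F)=1-O(\lambda^c)$ and*
$$\mathbb E[\Phi;\mathcal E\mid F]=u\Big(\int_{\mathcal N}\frac{\phi(\xi)}{|\xi|^2}\,d\xi+O(\lambda^c)\Big).\tag{5.1}$$
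*Here either $\Phi=\phi=1$, or we are in Setting I with $\Phi=|X_n|^2/(4Dn)$ and $\phi(\xi)=1-|\xi|/n$.*

*Proof.* By (H3), replacing $\Phi$ by $\min(\Phi,\ell^4)$ makes a negligible error. We do so.

**Step 1: reduction to a count.** Put $r=\lceil\sqrt K\rceil b$. Translates of a pair always refer to the same walk or walks. A new pair $\xi=(s,t)$ is *regular* if $\xi+[-r,r]^2\subset\mathcal N$ and, in Setting II, $|s|,|t|\ge r$. A hit $\xi$ is *leading* if there is no hit in $\xi+Q_b$.

Let $N_1$ be the number of regular leading hits. Let $N_2$ be the number of couples $(\xi,\xi')$ in which $\xi$ is a regular leading hit and $\xi'$ is an old or new hit outside $\xi+[-b,b]^2$. Then
$$|1_{\mathcal E}-N_1|\le1_{\{\text{there is an irregular new hit}\}}+N_2.\tag{5.2}$$
There are three cases to check.

- If $N_1=0$ and there is a new hit, take the lexicographically first new hit on the same walk or walks. It would be leading if it were regular, so it is irregular.
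- If $N_1=1$ and $\mathcal E$ fails, there is an old hit, so $N_2\ge1$.
- If $N_1\ge2$, then $N_2\ge N_1(N_1-1)$, because two leading hits cannot differ by an element of $Q_b\cup(-Q_b)$.

**Step 2: irregular hits.** The irregular new pairs are covered by $\lesssim mr/b^2\lesssim K^{3/2}$ closed squares $\Gamma$ of the grid of mesh $b$. Fix one such square. Take the standard decomposition at memory $b$ whose special times are the ends, the time $0$, and the endpoints of the two sides of $\Gamma$.

The two sides lie in different islands. Some gap $J$ of length at least $cm$ lies in the span of every pair of $\Gamma$. Given the islands and the other gap displacements, the mean number of values of $x_J$ that produce a hit in $\Gamma$ is $\operatorname{vol}_\Gamma$. The marks in $\Gamma$ play no part in $F$. So, as in Lemma 3,
$$\mathbb P(F,\text{ a hit in }\Gamma)\le C(Dm)^{-2}\bar E[1_F\operatorname{vol}_\Gamma]\lesssim(Dm)^{-2}wb^2\,\mathbb P(F).$$
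For the last step, (V) shows that the event $\{\operatorname{vol}_\Gamma>\ell^2wb^2\}$ contributes only a negligible multiple of $wb^2$. Summing over $\Gamma$,
$$\mathbb P(\text{an irregular new hit}\mid F)\lesssim K^{-1/2}u.\tag{5.3}$$

**Step 3: second hits.** Let $\mathbb P_-$ be the analogue of $\mathbb P$ with memory $b_-$. By (H5) at that memory, $\mathbb P\le4\mathbb P_-$. For an upper bound, we may also replace $Q_b$ by $Q_{b_-}$, both in $F$ and in the definition of a leading hit.

Let $(\xi,\xi')$ be a couple of pairs that could be counted in $N_2$. Both spans have length at least $b$. We claim that $|I_\xi\triangle I_{\xi'}|\ge b$. Indeed, $I_\xi$ contains exactly one of the two intervals of length $b$ adjacent to each endpoint of $\xi$. If the claim failed, $I_{\xi'}$ would have a boundary point within $b$ of each such endpoint. By regularity these boundary points would be the endpoints of $\xi'$, so $\xi'\in\xi+[-b,b]^2$, which is excluded.

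Take the standard decomposition at memory $b_-$ whose special times are the ends, the time $0$, and the endpoints of $\xi$ and $\xi'$. By the claim, the last bound of Lemma 3 applies with two gaps of length at least $cb$.

On $\{\Delta_\xi=0\}$, the leading condition says that the windows around the two endpoints of $\xi$, once recentred, satisfy $F_{b_-}$. These windows, and in Setting II the two windows around time $0$, lie in distinct inner islands. The two avoidance conditions use disjoint sets of marks, which contain neither $\xi$ nor $\xi'$. So their $\bar E$-weight is at most $C(w/\beta)\mathbb P(F)$. Integrating over $\xi$ and $\xi'$,
$$\mathbb E[N_2\mid F]\lesssim\beta^2m^4(Db)^{-4}\,\frac w\beta\lesssim K^4\lambda u\lesssim\lambda^{9/10}u.\tag{5.4}$$
The same argument with a single old pair gives $\mathbb P(\mathcal O^c\mid F)\lesssim\beta m^2(Db)^{-2}\lesssim K^2\lambda$. This is the first assertion of the lemma.

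**Step 4: the main term.** We have
$$\mathbb E[\Phi N_1;F]=\beta\int_{\text{regular}}\mathbb E[\Phi\,\Psi_\xi;\Delta_\xi=0]\,d\xi .$$
Here $\Psi_\xi$ is the probability over the marks that $F$ holds and that the recentred windows around the endpoints of $\xi$ satisfy $F_b$.

Use (2.2) at memory $b$. Take as islands exactly the windows of radius $b$ on which $\Psi_\xi$ depends. There are at most six gaps, each of length at least $r/2$. The span $I_\xi$ contains one or two of them, and one of these has length at least $m/3$.

Replace the gap kernels, one at a time, by $h\tilde h\,p_{D|J|}$. Use the pointwise bound in (H2) for that long gap, whose displacement is determined by $\Delta_\xi=0$, and use (2.1) for the other gaps. The total error is $\lesssim K^{-1/6}(Dm)^{-2}(w/\beta)\mathbb P(F)$.

After the replacement, the islands are independent with law $\mu_{2b}$, and the gap displacements have independent Gaussian weights. The mean of $\Psi_\xi$ is $(w/\beta)\mathbb P(F)$, up to a negligible error. By Lemma 2(b), every island has diameter at most $\ell^3\sqrt{Db}$ outside a negligible set. Given such islands, the Gaussian weight of $\{\Delta_\xi=0\}$ is
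$$(2\pi D|\xi|)^{-2}\big(1+O(\lambda^c)\big).\tag{5.5}$$
Lattice sums of Gaussians may be replaced by integrals here, since all variances are at least $c\sqrt K$.

In Setting I, on $\{\Delta_\xi=0\}$, the endpoint $X_n$ equals the sum of the displacements of the two outer gaps, up to $O(\ell^3\sqrt{Db})$. These gaps are unconstrained and have total length $n-|\xi|-2b$. So $\Phi$ averages to $\phi(\xi)+O(\lambda^c)$. In all cases, therefore,
$$\beta\,\mathbb E[\Phi\,\Psi_\xi;\Delta_\xi=0]=\mathbb P(F)\,\frac u{|\xi|^2}\big(\phi(\xi)+O(\lambda^c)\big).$$
The integral of $|\xi|^{-2}$ is $\lesssim1$ over $\mathcal N$ and $\lesssim K^{-1/2}$ over the irregular pairs. Together with (5.2)–(5.4), this proves (5.1). ∎

*Proof of Proposition 6.* In discrete time, replacing the sums below by integrals costs $\lesssim1/m\le1/K$.

**The amplitude.** In Setting I, $q_n^{2m}/q_n^m=1-\mathbb P(\mathcal E)/\mathbb P(\mathcal O)$. Since $\int_m^{2m}(n-t)t^{-2}dt=n/(2m)-\log2$, Lemma 7 gives
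$$\log\frac{q_n^{2m}}{q_n^m}=-u\Big(\frac n{2m}-\log2+O(\lambda^c)\Big).$$
By (H1), $\log a_m=2\log q_{n_0}^m-\log q_{2n_0}^m$ up to a negligible error, and likewise for $2m$. The terms linear in $n$ cancel, leaving $u(\log2+O(\lambda^c))$.

**The diffusion constant.** Take $\Phi=|X_n|^2/(4Dn)$, and put $\bar\Phi=\mathbb E[\Phi\mid\mathcal O]=v_n^m/(Dn)$. By (2.1), (H3) and the first assertion of Lemma 7, $\bar\Phi=1+O(\lambda^c)$. Hence
$$\frac{v_n^{2m}-v_n^m}{Dn}=\frac{\mathbb E[\bar\Phi-\Phi;\mathcal E]}{\mathbb P(\mathcal O\setminus\mathcal E)}=u\Big(\int_m^{2m}\frac{n-t}{nt}\,dt+O(\lambda^c)\Big)=u\Big(\log2-\frac mn+O(\lambda^c)\Big).$$
Multiply by $Dn$, subtract the case $n=n_0$ from the case $n=2n_0$, and apply (H4) at both memories. This gives $D_{2m}-D_m=Du(\log2+O(\lambda^c))$. Finally, $D_m=D(1+O(\lambda^c))$ by (3.1).

**The repulsion.** In Setting II,
$$\mathbb P(F\cap\mathcal O)=\big(q_{2n_0}^m/q_{2n_0}^b\big)^2\,(P_{2n_0}^m)^{\otimes2}(F_m).$$
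By Lemma 2(a), the last factor is $w_m/\beta$ up to a negligible error. The same formula with $2m$ in place of $m$ gives $\mathbb P(F\cap(\mathcal O\setminus\mathcal E))$. So, up to a negligible error,
$$\frac{w_{2m}}{w_m}=\big(1-\mathbb P(\mathcal E\mid F\cap\mathcal O)\big)\Big(\frac{q^m_{2n_0}}{q^{2m}_{2n_0}}\Big)^2 .$$
Apply Lemma 7 to both factors. The contributions of pairs within one walk cancel, and
$$\log\frac{w_{2m}}{w_m}=-u\Big(\iint_{Q_{2m}\setminus Q_m}\frac{ds\,dt}{(|s|+|t|)^2}+O(\lambda^c)\Big).$$
The region occupies two quadrants. Each contributes $2\int_m^{2m}\int_0^s(s+t)^{-2}\,dt\,ds=\log2$. ∎

## 6. The induction

Let $K_0$ be the least power of two with $K_0\ge\lambda_0^{-1/40}$, and put $m_*=K_0^4$.

**Proposition 8.** *If $\lambda_0$ is small enough, every memory $m\ge K_0$ satisfies (H), (B) and (V), and*
$$0\le\log(z_{2m}/z_m)\le C\lambda_m^{1/2}/m.\tag{6.1}$$
*For $m\ge m_*$, each of the three quantities in Proposition 6 equals $u_m(\log2+O(\lambda_m^c))$.*

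*Proof.* **Initial memories.** For $K_0\le m\le m_*$, apply Proposition 4 with $b=1$. It gives (H) and $\log z_m\le C\lambda_0^{1/2}/m$. With (H1), this gives $\nu_t(1)\le2$ for all $t$, and hence (B).

For two free walks, the mean number of mutual hits in $Q_m$ is at most $C\lambda_0m^2\le C\lambda_0^{4/5}$. By (3.2) and Lemma 2(a), $w_m/\beta=1-O(\lambda_0^c)$. So in this range,
$$a_m,\quad D_m/D_0,\quad w_m/\beta\;=\;1+O(\lambda_0^c).\tag{6.2}$$
At memory $1$ we have $w\ge\beta/2$ and $\operatorname{vol}\le4\beta$, so (V) holds there. Lemma 5 then gives (V) throughout the initial range.

**Induction step.** Let $m\ge m_*$. Assume the hypotheses at all memories from $K_0$ to $m$, and the stated estimates for all doublings up to $m$. Then $\lambda_m\le2\lambda_0$. Moreover, at each doubling beyond $m_*$, the quantity $1/\lambda$ increases, and by at most $1$. Hence
$$K^2\le4(2/\lambda_0+\log_2m)^{1/20}\le m^{3/4},$$
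so $b_-=m/K^2\ge K_0$.

There are $O(\ell_m)$ doublings between $b_-$ and $m$. Over those beyond $m_*$, $1/\lambda$ changes by $O(\ell_m)$, so $D$ and $w$ change by factors $1+O(\ell_m\lambda_m)$. If $b_-<m_*$, it follows that $\lambda_m\asymp\lambda_0$, and (6.2) covers the remaining doublings.

So Proposition 6 applies, and $u_b=u_m(1+O(\lambda_m^c))$. This gives (H) at $2m$ and the three estimates. The constants do not deteriorate, because we used the earlier estimates only to within, say, ten per cent. The sequence $z_m$ is nondecreasing, so (3.1) with base $b$ gives (6.1).

By the three estimates, $D$, $a$ and $w/\lambda^2$ increase beyond $m_*$, while $a\lambda^{3/4}$ decreases. Thus at memory $2m$ we have $D\ge1/8$, $w\ge\lambda^2\beta$ and $a\le\lambda^{-3/4}$. Lemma 5 with base $b$ completes (V).

It remains to bound $z_{2m}^tq_t^{2m}$. For $t<100K_0$ it is at most $z_{2m}^t\le2$. Otherwise let $m'$ be the largest memory with $m'\le\min(2m,t/100)$. Either $m'=2m$ or $t<200m'$, so summing (6.1) gives $(z_{2m}/z_{m'})^t\le2$. By (H1) at $m'$,
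$$z_{2m}^tq_t^{2m}\le2z_{m'}^tq_t^{m'}\le2(a_{m'}+1)\le Ca_{2m}\le\lambda_{2m}^{-1}.$$
This is (B). ∎

**Solving the recursion.** Proposition 8 gives $\log(u_{2m}/u_m)=-4u_m(\log2+O(\lambda_m^c))$. Therefore
$$u_{2m}^{-1}-u_m^{-1}=4\log2+O(\lambda_m^c),\tag{6.3}$$
and $u_m\asymp1/\log m$ as $m\to\infty$.

The increments of $\log(a_mu_m^{1/4})$ and $\log(D_mu_m^{1/4})$ are $O(u_m\lambda_m^c)=O(\lambda_m^c-\lambda_{2m}^c)$. So both sequences converge, with tails $O(\lambda_m^c)$. In particular $D_m\asymp(\log m)^{1/4}$ and $\lambda_m\asymp(\log m)^{-1/2}$, with constants that depend on the model.

Now (6.3) gives $u_m^{-1}=4\log m\,(1+O((\log m)^{-c}))$. Put $A=\lim a_m(4u_m)^{1/4}$ and $\mathsf D=\lim D_m(4u_m)^{1/4}$. Then
$$\frac{a_m}A,\ \frac{D_m}{\mathsf D}=(\log m)^{1/4}\big(1+O((\log m)^{-c})\big).\tag{6.4}$$
Comparing the limits with their values at $m_*$, and using (6.2), gives the formula for $A$ and $\mathsf D$ in Theorem 1. Finally, $z_c=\lim z_m$ exists by (6.1), and $\log(z_c/z_m)\le C\lambda_m^{1/2}/m$.

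## 7. Proof of Theorem 1

Constants may now depend on the model. For large $n$, choose a memory $m$ with $n/m\asymp(\log n)^{1/20}$. Unlabelled data refer to this memory. Then $n/m\asymp\lambda^{-1/10}$ and $\ell\asymp\log\log n$. By (H5) and the bound on $z_c/z_m$,
$$q_n=q_n^m\big(1-O(\lambda^{1/2})\big),\qquad P_n\le\big(1+O(\lambda^{1/2})\big)P_n^m,\qquad(z_c/z)^n=1+O(\lambda^{2/5}).\tag{7.1}$$

**Parts 1 and 2.** By (7.1) and (H1), $z_c^nq_n=a(1+O(\lambda^c))$. By (7.1), (2.1) and (H3), $E_n|X_n|^2=4Dn(1+O(\lambda^c))$. Now apply (6.4).

**Two crude bounds.** Put $g_t(x)=z_c^tq_t(x)$ and $R_t=(3+t)^{1/2}\log^{1/8}(3+t)$. By (H3) at a memory in $[t,2t)$ when $t$ is large, and trivially otherwise,
$$z_c^tE\big[W\exp\big(c\max_{s\le t}|X_s|/R_t\big)\big]\le C\log^C(3+t).\tag{7.2}$$
By Lemma 2(c),
$$g_n(x)\le Ca(Dn)^{-2}\quad\text{for all }x.\tag{7.3}$$
Cut a walk in half. One half has displacement at least $|x|/2$. Applying (7.2) to that half and (7.3) to the other gives
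$$g_t(x)\le C(3+t)^{-2}\log^C(3+t)\,e^{-c|x|/R_t}.\tag{7.4}$$

**Part 3.** Split $(0,n]$ into $M=\lceil\ell^{10}\rceil$ gaps of equal length, up to rounding, separated by islands of length $m$. By (7.1), (2.2) and (2.1), the gap displacements under $P_n$ are within total variation distance $O(\lambda^c)$ of independent lattice Gaussians. These have covariance $(1+o(1))Dn/M$ times the identity.

By cutting, part 1 and (7.2), the following holds outside an event of probability at most $(\log n)^Ce^{-c\ell^2}=o(1)$. Every gap has diameter at most $\ell^2R_{n/M}=o(R_n)$, and the diameters of the islands sum to at most $M\ell^2R_m=o(R_n)$.

So the rescaled path is uniformly close to a rescaled random walk with $M\to\infty$ independent lattice Gaussian steps. Donsker's theorem for triangular arrays, with (6.4), proves part 3.

**Part 4.** We first show that
$$g_n(x)=a\big(p_{Dn}(x)+O(\lambda^c)(Dn)^{-2}\big)\qquad\text{for }|x|\ge\ell^2R_m.\tag{7.5}$$
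By (H2), this formula holds for $z_c^nq_n^mP_n^m(X_n=x)$. We must subtract the paths that have a loop.

For loops with $m<|\xi|<n-m$, use (3.2) to pass to the memory $b$ of Proposition 6. Apply Lemma 3 to the pairs $(0,n)$ and $\xi$. For every $x$ this gives
$$\beta\int_{m<|\xi|<n-m}P_n^m(X_n=x,\Delta_\xi=0)\,d\xi\le C\beta n^2(Dm)^{-4}\le C\lambda^{3/5}(Dn)^{-2}.\tag{7.6}$$
The other loops have the form $(s,n-s')$ with $s+s'\le m$. Cut at their endpoints. By Lemma 2(c), (7.2) and (7.4), their total weight is at most
$$Ca(Dn)^{-2}\int_0^m\!\!\int_0^m(g_s*g_{s'})(x)\,ds\,ds'\le(Dn)^{-2}(\log n)^Ce^{-c|x|/R_m}.$$
This proves (7.5).

Now put $n_x=|x|^2(\log|x|)^{-1/4}$ and $\Lambda=(\log\log|x|)^4$. By (7.4), times below $n_x/\Lambda$ contribute $o(|x|^{-2})$ to $G_c(x)$. By (7.3), times above $\Lambda n_x$ contribute $O(\Lambda^{-1}|x|^{-2})$.

Between these times (7.5) applies, and $a,D$ are constant up to a factor $1+O((\log|x|)^{-c})$. The errors sum to $O(\Lambda(\log|x|)^{-c}|x|^{-2})$. Since $\int_0^\infty p_t(x)\,dt=1/(2\pi^2|x|^2)$ and $a/D\to A/\mathsf D$, part 4 follows.

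**Part 5.** Regard time as the circle $\mathbb Z/n\mathbb Z$. First keep only the factors of the weight whose two times are at cyclic distance at most $m$. Use one island and one gap. By (H2) and (H3), $z^n$ times the resulting total weight is
$$\int Z_{n-m}(\sigma,\sigma;-\sigma_m)\,\nu_m(d\sigma)=(2\pi Dn)^{-2}\big(1+O(\lambda^c)\big).$$
The omitted pairs have $m<|\xi|<n-m$. By (7.6), restoring them changes this by at most $Ca\lambda^{3/5}(Dn)^{-2}$. Since $a\asymp\lambda^{-1/2}$, that is a relative error $O(\lambda^{1/10})$. Now apply (7.1) and (6.4). ∎

## 8. The nearest-neighbour model in discrete time

In model (NN), the coordinate sum of $X_n$ has the parity of $n$. Make two replacements throughout.

- Replace $p_{Dn}(x)$ by $\big(1+(-1)^{n+x_1+\dots+x_4}\big)p_{Dn}(x)$.
- Replace $[-\pi,\pi]^4$ by its subset $\{|k_1|\le\pi/2\}$, which is a fundamental domain for the shift by $(\pi,\pi,\pi,\pi)$.

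The bounds on $\hat P$ in Section 2.2 hold on this domain, and Fourier inversion over it produces exactly the parity factor. All upper bounds are unchanged.

The weight (5.5) acquires the factor $1+(-1)^{|\xi|}$. This averages to $1$ in the sum over $\mathcal N$, with an error $\lesssim1/m$, so Lemma 7 is unchanged. The parity factor in (7.5) likewise averages to $1$ in the sum over $n$. This proves parts 1–4 for (NN). ∎
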